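\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}

\title{Bounds for monochromatic solutions to $\{x,y,x+y,xy\}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that $N=\exp\exp\exp\exp(O(r^2\log^2 r))$ is large enough for every $r$-colouring of $[N]$ to give the same colour to $x$, $y$, $x+y$ and $xy$ for some $x>y>2$. Two of the four exponentials are necessary.
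\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hindman \cite{Hin79} conjectured that the pattern $\{x,y,x+y,xy\}$ is partition regular in $\N$. A proof was recently given by OpenAI \cite{Ope26}, but it supplies no estimate for the smallest monochromatic copy. We prove the conjecture with a bound of small, fixed tower height.

\begin{theorem}\label{main}
For some absolute constant $C$, the following is true for all $r\ge2$. If
\[N\ge\exp\exp\exp\exp(Cr^2\log^2r)\]
and $[N]=\{1,\dots,N\}$ is coloured with $r$ colours, then one colour class contains $\{x,y,x+y,xy\}$ for some $x>y>2$.
\end{theorem}

\begin{remarks}
The constant $C$ is effective. The proof does not rely on any result of \cite{Ope26}, and it uses no nilsequences, no inverse theorem for the Gowers norms and no form of Szemer\'edi's or van der Waerden's theorem. The deepest result quoted is Weyl's inequality for quadratic polynomials.
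\end{remarks}

Some $N\ge2^{2^r}$ is needed, since an interval $[2^{2^i},2^{2^{i+1}})$ never contains all of $x$, $y$ and $xy$. Thus Theorem \ref{main} is within two exponentials of the truth. We have not been able to close this gap.

\subsection{Previous results}
Green and Sanders \cite{GS16} proved the analogue of Hindman's conjecture in prime fields. Moreira \cite{Mor17} treated $\{x,x+y,xy\}$ in $\N$, and Alweiss \cite{Alw24} found a second proof of his theorem. The four-term pattern was settled for two colours without computer search by Bowen \cite{Bow25}, and over $\Q$ by Bowen and Sabok \cite{BS24}. Alweiss \cite{Alw23} obtained all subset sums and products of $k$ rationals. The same statement in $\N$ is the theorem of \cite{Ope26}, whose proof combines higher order Fourier analysis, ultrafilter limits and nilpotent polynomial recurrence.

Quantitative work has concerned smaller patterns. Building on ideas of Richter \cite{Ric25}, Green and Sawhney \cite{GS25} showed that $N=\exp\exp(r^{50})$ suffices for $\{x+y,xy\}$ when $r$ is large. In \cite[Section 8]{GS25} they describe obstacles to adding even the single term $x$. Richter and Tsinas \cite{RT26} prove a density theorem for $\{x,x+y,xy\}$ and ask whether it can be made effective. We know of no explicit bound in the literature for the four-term pattern in $\N$ with an arbitrary number of colours.

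\subsection{Proof outline}
We construct random integers $X_{uv}$, indexed by the edges of a complete graph, with $X_{uv}X_{vw}=X_{uw}$. A Ramsey argument yields a triangle for which $x=X_{uv}$, $y=X_{vw}$ and $xy$ lie in one colour class $A$. To deal with $x+y$ we replace $1_A$ by a model $F$, taking values in $[0,1]$, with three properties.
\begin{itemize}
\item Replacing $1_A(x+y)$ by $F(x+y)$ barely changes a weighted count of quadruples.
\item $F(x)$ is rarely small when $x\in A$.
\item Along the progressions we need, $F$ is close to a function of few quadratic phases.
\end{itemize}
It then suffices to make $F(x+y)$ large for all triangles at once. This plan, and the divisor weights used in it, follow \cite{Ope26}. Choosing the multipliers one at a time, each highly divisible in terms of the previous ones, goes back to \cite{Mor17,Alw23}. The bound comes from two new results, both with polynomial dependence.

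The first is an inverse theorem, Proposition \ref{inverse}. As in \cite{GS16}, it exploits the symmetry $(x,y)\mapsto(x/q,qy)$, and the obstructions it finds are quadratic phases. A qualitative reduction to quadratic phases in the integers, using Host--Kra theory, appears in \cite[Proposition 3.1]{ZZ26}. We cannot afford to use all multipliers $q$ in a long interval, but a positivity argument shows that a sparse random sample is enough. The weights are removed by the densification method of Conlon, Fox and Zhao \cite{CFZ15}. The model is then built from dual functions, as in \cite{GT08}, by an energy increment over nested progressions, as in \cite{GS25}.

The second is a recurrence theorem, Proposition \ref{recur}. If one measure-preserving map shifted all the $X_{uv}$, then Poincar\'e recurrence would finish the proof. No such map is available, because these numbers are multiplicatively dependent. Instead we multiply $X_{uv}$ by $2^{d_v-d_u}$, with the $d_v$ random. We show that each phase then either moves independently of all the others, or depends on $d_v-d_u$ in a rigid way. Phases of the rigid kind have starting points which are jointly equidistributed over the edges. This restores enough invariance to run Poincar\'e's argument.

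The recurrence theorem is applied once for each multiplier. The graph has $\exp(O(r\log r))$ vertices, but by arranging them in a binary tree we need only $O(r\log r)$ multipliers.

\subsection{Notation}
We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. Quadratic polynomials have real coefficients and degree at most $2$. Implied constants are absolute, and $c$ denotes a small positive absolute constant which may vary. Probability distributions are compared in total variation. Since unused colours may be added, we assume throughout that $r$ is large.

\section{A random configuration}\label{config}

\subsection{A Ramsey lemma}
Put $J=\lceil10r\log r\rceil$ and $K=2^J$. The \emph{vertices} are $0,\dots,K-1$. Write $v=\sum_{j=1}^Jv_j2^{j-1}$ in binary, and let $\hgt(u,v)$ be the largest $j$ with $u_j\ne v_j$. A \emph{triangle} will always mean a triple $u<v<w$ with $\hgt(u,v)<\hgt(v,w)$. Its \emph{height} is $\hgt(v,w)$ and its \emph{apex} is $w$. In a triangle of height $j$ we have $u_j=v_j=0$ and $w_j=1$. For related Ramsey theorems with ordered gaps, see \cite{CFS13}.

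\begin{lemma}\label{ramsey}
Every $r$-colouring of the pairs of vertices has a monochromatic triangle.
\end{lemma}
\begin{proof}
Suppose not. We follow a nonempty set $X$ inside a dyadic block of vertices, starting with all vertices and halving the block at each step. If the density of $X$ on one half is at least $3/2$ times its density on the block, restrict to that half. Otherwise $X$ keeps at least half its density on both halves. In that case choose $w\in X$ in the right half, and keep those elements of $X$ in the left half which are joined to $w$ in the most popular colour. The density drops by a factor of at most $2r$. That colour occurred inside the old $X$ and cannot occur inside the new one, so there are at most $r$ steps of this kind. After $J$ steps we obtain $(3/2)^{J-r}(2r)^{-r}\le1$, which is false.
\end{proof}

\subsection{Setting up parameters}
Let $C_1$ be a large absolute constant and set
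\[\delta_j=\exp(-K^{4j+4}),\qquad \eps=\delta_{J+1},\qquad S=\lceil\exp(\eps^{-C_1})\rceil.\]
A quantity is \emph{moderate} if it is at most $\exp(\eps^{-O(1)})$, with an implied constant independent of $C_1$. It is \emph{negligible} if its absolute value is at most a moderate multiple of $S^{-c}$. We choose $C_1$ last, so that negligible quantities are smaller than $\eps^{100}$.

Define
\[L=\Big(2^S\,S!\prod_{i\le2S}(2^i-1)\Big)^{100},\qquad H=L^{3S},\qquad I_\ell=L^{S-\ell}\cdot[L^{2\ell}]\quad(\ell\in[S]).\]
Then $\log H\ll S^3$, and $sI_\ell\subset I_{\ell+1}$ for all $s\in[L]$. A \emph{sample} of a set $I\subset[H^2]$ is a multiset $I^*$ of $S^6$ elements of $I$ such that
\begin{equation}\label{sample}
|\E_{t\in I^*}e(\psi(t))-\E_{t\in I}e(\psi(t))|\le1/S
\end{equation}
for every quadratic $\psi$. A random multiset has this property, by Hoeffding's inequality and a union bound over a net of $H^{O(1)}$ polynomials. Fix samples $I_\ell^*$ of $I_\ell$ and $\cS$ of $[H^2]$.

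Consider the free abelian group with one generator for each element of $\cS$ and for each of the first $S$ primes. Each element of this group has a value in $\Q_{>0}$, which is what we mean when we use it in arithmetic. For a vertex $v$, let $\cC_v$ be the box of elements with all exponents in $[S^{8v+8}]$. We use two facts about a uniformly random $a\in\cC_v$.
\begin{itemize}
\item[(B1)] Multiplying or dividing $a$ by a generator, or by an element of $\cC_u$ with $u<v$, changes its law by $O(1/S)$.
\item[(B2)] It takes any given value with probability at most $2^{-S}$.
\end{itemize}

Let $M_0$ be the product of $H$, all elements of all the $I_\ell^*$, all nonzero $|q^2-q'^2|$ with $q,q'\in\cS$, and the largest value of an element of $\cC_{K-1}$. Put
\[M=M_0^S,\qquad T_k=M^{S+1-k}\cdot[M^{2k}]\quad(k\in[S]),\]
so that $\log M\le S^{10K}$. Finally put
\[R=S^{1000K},\qquad W=\prod_{p\le R}p,\qquad Y_i=\exp(R^{2(K-i)+2})\quad(1\le i<K).\]
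Let $\mu_i$ be the probability measure on the integers $m\in[Y_i,Y_i^R]$ coprime to $W$, with weights proportional to $1/m$.

\subsection{The configuration}
Make the following choices independently.
\begin{itemize}
\item For $1\le i<K$, choose $m_i$ according to $\mu_i$.
\item For each vertex $v$, choose $a_v\in\cC_v$ and $d_v\in[S]$ uniformly.
\item For each $j\in[J]$, choose $k_j\in[S]$ and then $t_j\in T_{k_j}$ uniformly.
\item For each $j\in[J]$, choose an integer $\ell_j\in[S/3,2S/3]$ and then $t_j'\in I^*_{\ell_j}$ uniformly.
\end{itemize}
Define $Q_j=4^SWt_jt_j'(Q_1\cdots Q_{j-1})^2$, and for $u<v$ put
\[B_{uv}=\prod_{j=1}^JQ_j^{v_j-u_j},\qquad n_{uv}=m_{u+1}\cdots m_v,\qquad X_{uv}=B_{uv}\,2^{d_v-d_u}\frac{a_v}{a_u}\,n_{uv}.\]
These $X_{uv}$ are positive integers, because $4^SM\mid B_{uv}$. They satisfy $X_{uv}X_{vw}=X_{uw}$ and
\begin{equation}\label{size}
X_{uv}\le\exp(R^{2K+2})\le\exp\exp\exp\exp(O(J^2)).
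\end{equation}

Let $(u,v,w)$ be a triangle of height $j$. We attach to it the notation
\[x=X_{uv},\quad y=X_{vw},\quad n=n_{uv},\quad d=d_v-d_u,\quad a=a_v/a_u,\quad \sigma=a_w/a_u,\]
\[s=2^{2S+d_u-2d_v+d_w},\qquad\rho=st_j',\qquad U=\frac{B_{vw}\,n_{vw}}{4^St_jt_j'B_{uv}}.\]
Then $\rho\mid M_0$ and
\begin{equation}\label{sum}
x=B_{uv}2^da\,n,\qquad x+y=B_{uv}2^da\,(n+U\rho t_j\sigma/a^2).
\end{equation}
The integer $U$ is $Wn_{vw}$ times a product of nonnegative powers of $Q_1,\dots,Q_{j-1}$. In particular $W\mid U$ and $U\le Y_{u+1}^{3/R}$, and so $x>y>2$.

Call $U$ \emph{regular} if $\sum_{p\mid U,\,p>R}1/p\le2R^{-1/2}$. The $Q_i$ have at most $R^{1/4}$ distinct prime factors exceeding $R$, and $\PP(q\mid m_i)\le2/q$ for all $q$. By Markov's inequality, $U$ is therefore regular with probability $1-O(1/S)$. By (B1), each of the pairs $(a,\sigma)$ and $(a,\sigma/a)$ is within $O(1/S)$ of being uniform on $\cC_v\times\cC_w$.

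\section{Pseudorandomness of divisor weights}\label{weights}

In Sections \ref{weights}--\ref{models} we fix a triangle $(u,v,w)$ and a regular value of $U$. Write $Y=Y_{u+1}$ and $\mu=\mu_{u+1}$, and let $\E_n$ denote expectation with respect to $\mu$. Define
\[\nu(n)=\E\,m1_{m\mid n},\qquad m=m_{u+2}\cdots m_v.\]
For fixed $m$, the law of $m\,m_{u+1}$ agrees with $m1_{m\mid n}\,d\mu(n)$ except near the ends of its range. Since $m\le Y^{2/R}$, it follows that
\begin{equation}\label{law}
\text{the law of $n_{uv}$ is within $O(1/R)$ of $\nu\,d\mu$.}
\end{equation}
This variable is independent of $U$ and of all the choices other than the $m_i$.

We abbreviate $n+Uh$ to $n\oplus h$, and we always have $|h|\le M^{4S}$. Such a shift changes $\mu$ by $O(Y^{-2/3})$, whereas $\nu\le Y^{2/R}$. We therefore treat these shifts as measure-preserving, and $\mu$ as uniform on progressions of this extent. The resulting errors are $O(Y^{-c})$ and are omitted.

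The next two lemmas are of a standard kind and are proved in Appendix \ref{app}.

\begin{lemma}\label{forms}
Let $b\le64$. Then $\E_n\prod_{i=1}^b\nu(n\oplus h_i)\le2^{\sqrt S}$. If the $h_i$ are distinct, this average is $1+O(R^{-1/3})$.
\end{lemma}

A \emph{basic function} is a real function of the form
\[n\mapsto\E_{t\in T_k}\,\beta_0(t)\beta_1(n\oplus l_1t)\beta_2(n\oplus l_2t),\]
where $l_1,l_2\in M_0^{-5}\Z$ are distinct, nonzero and of size at most $M_0^5$, and where $|\beta_0|\le1$ and $|\beta_1|,|\beta_2|\le\nu+1$. It is \emph{bounded} if $|\beta_1|,|\beta_2|\le1$. A \emph{piecewise quadratic phase} is a function $\chi$ for which $\Z$ is partitioned into progressions $n\oplus h_0\cdot[H_0]$, with $H_0\ge L$ and $h_0H_0\le M^{3S}$, on each of which $\chi$ has the form $\gamma e(\psi)$ with $|\gamma|\le1$ and $\psi$ quadratic.

\begin{lemma}\label{orth}
\textup{(i)} If $E_1,E_2$ are basic functions then $|\E_n(\nu-1)E_1E_2|\le1/S$.

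\textup{(ii)} Let $E$ be a product of at most $\sqrt S$ bounded basic functions, let $\chi$ be a piecewise quadratic phase, and let $|h|\le M^{3S}$. Then $|\E_n(\nu(n\oplus h)-1)E(n)\chi(n)|\le1/S$.
\end{lemma}

\section{An inverse theorem}

Inner products and norms of functions of $(a,n)$ are taken with $a$ uniform in $\cC_v$ and $n$ distributed according to $\mu$. Such functions are extended by zero to $a\notin\cC_v$. For $k\in[S]$ and $\rho\mid M_0$, equation \eqref{sum} leads us to the form
\[\Lambda_{k,\rho}(\varphi,g_1,g_2,g_3)=\E_{a\in\cC_v,\,\sigma\in\cC_w,\,t\in T_k}\E_n\;\varphi(a,n\oplus\rho t\sigma/a^2)\,g_1(a,n)\,g_2(\sigma/a,t)\,g_3(\sigma,n,t).\]
Its four arguments are real functions, and they correspond to $x+y$, $x$, $y$ and $xy$.

\begin{definition}
A \emph{dual function of level $k$} is a function
\[\cD(a,n)=\E_{\sigma\in\cC_w,\,t\in T_k}\;g_1\big(a,n\oplus(-\rho t\sigma/a^2)\big)\,g_2(\sigma/a,t)\,g_2'(\sigma,t)\,\beta\big(n\oplus\rho t\sigma(\tilde a^{-2}-a^{-2})\big),\]
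where $\rho\mid M_0$, $\tilde a\in\cC_v$, the functions $g_1,g_2,g_2',\beta$ are $1$-bounded, and $g_1(a,\cdot)=0$ whenever $a$ and $\tilde a$ have the same value.
\end{definition}

Each $\cD(a,\cdot)$ is an average of bounded basic functions. Also $\langle\varphi,\cD\rangle=\Lambda_{k,\rho}(\varphi,g_1,g_2,g_3)$ with $g_3=g_2'(\sigma,t)\beta(n\oplus\rho t\sigma/\tilde a^2)$. We first show that dual functions control the weighted count.

\begin{lemma}\label{densify}
Suppose that $|\varphi|\le\nu+1$, $|g_1|\le\nu$, $|g_2|,|g_3|\le1$ and $|\Lambda_{k,\rho}(\varphi,g_1,g_2,g_3)|\ge\eps$. Then $|\langle\varphi,\cD\rangle|\ge\eps^{20}$ for some dual function $\cD$ of level $k$.
\end{lemma}
\begin{proof}
If $E$ is an average of basic functions then $\|E\|_4\ll1$ by Lemma \ref{forms}. Cauchy--Schwarz, Lemma \ref{orth}(i) and H\"older's inequality then give
\begin{equation}\label{stash}
\E_n(\nu+1)|E|\ll\|E\|_2+S^{-1/2}\ll\|E\|_1^{1/3}+S^{-1/2}.
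\end{equation}

Write $g_1=\nu g$ with $|g|\le1$. Apply Cauchy--Schwarz in $(\sigma,t,n)$, with weight $\nu(n)$, to remove $g_3$. This duplicates $a$, and we call the second copy $\tilde a$. Pairs with the same value contribute negligibly, by (B2) and Lemma \ref{forms}. So for some $\tilde a$ we have
\[\E_{a,\sigma,t,n}\;G(a,n)\,\varphi(a,n\oplus\rho t\sigma/a^2)\,\varphi(\tilde a,n\oplus\rho t\sigma/\tilde a^2)\,g_2(\sigma/a,t)\,g_2(\sigma/\tilde a,t)\gg\eps^2,\]
where $|G|\le\nu$, and $G(a,\cdot)=0$ when $a$ and $\tilde a$ have the same value.

For every other $a$, the function $G(a,\cdot)$ is integrated against an average of basic functions. Replace it by the sign of that average. By \eqref{stash} the resulting expression is $\gg\eps^6$. Now $\varphi(\tilde a,\cdot)$ is also integrated against an average of basic functions. Replacing it by a sign $\beta$ in the same way leaves an expression which is $\gg\eps^{18}$ and has the form $\langle\varphi,\cD\rangle$.
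\end{proof}

A \emph{direction of level $k$} is an integer $\lambda=a't_0$ with $a'\in\cC_w$ and $t_0\in T_k$. For each $\lambda$ and $a\in\cC_v$, fix a partition of $\Z$ into progressions $n\oplus(\lambda/a)\cdot[H]$. We call these \emph{blocks}.

\begin{proposition}\label{inverse}
Let $\cD$ be a dual function of level $k_1$, and let $\lambda$ be a direction of level $k<k_1$. Suppose that $|\varphi|\le1$ and $\langle\varphi,\cD\rangle\ge\eta\ge1/\log S$. Then there is a real function $\phi(a,n)$, quadratic on each block, with $\langle\varphi,\cos2\pi\phi\rangle\gg\eta^{10}$.
\end{proposition}
\begin{proof}
Since $k<k_1$, the substitution $t\mapsto t+\theta\lambda$ changes the uniform law on $T_{k_1}$ by $O(M^{-1/2})$ whenever $\theta\in M_0^{-3}\Z$ and $|\theta|\le M_0^8$. All the shifts of $t$ below are of this kind.

By (B1) we may replace $(a,\sigma)$ by $(b/q,bb')$, with $b\in\cC_v$, $b'\in\cC_w$ and $q\in\cS$ uniform. So for some $b'$,
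\[\E_{b,q,n}\big|\E_{t\in T_{k_1}}\varphi(b/q,n\oplus\rho tb'q^2/b)\,g_2(b'q,t)\,g_3(bb',n,t)\big|\gg\eta.\]
Apply van der Corput's inequality in $t$, with shifts that are multiples of $\lambda/\rho b'$. We find $1\le h\ll\eta^{-2}$ and $1$-bounded functions $G_2,G_3$ such that
\[\big|\E_{b,q,n,t}\;\Phi_q(b,n\oplus\rho tb'q^2/b)\,G_2(q,t)\,G_3(b,n,t)\big|\gg\eta^2,\]
where $\Phi_q(b,n)=\varphi(b/q,n\oplus h\lambda q^2/b)\,\varphi(b/q,n)$.

Let $\mathsf T^z$ be the operator $\Phi(b,n)\mapsto\Phi(b,n\oplus z/b)$. We regard these as commuting unitary operators; formally, one multiplies by $\sqrt\mu$ and uses the shift on $\ell^2(\Z)$. Cauchy--Schwarz in $(b,n,t)$ removes $G_3$ and gives
\[\E_{q,q'\in\cS}\E_t\big|\langle\mathsf T^{\rho b'(q^2-q'^2)t}\Phi_q,\Phi_{q'}\rangle\big|\gg\eta^4.\]
By \eqref{sample}, $q$ and $q'$ have the same value with probability $O(1/S)$. For the other pairs, shift $t$ by $ih\lambda/\rho b'(q^2-q'^2)$ and average over $i\in[H^6]$. With $\mathsf V=\mathsf T^{h\lambda}$, this gives
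\[\E_{q,q',t}\,\E_{i\in[H^6]}\big|\langle\mathsf V^i\,\mathsf T^{\rho b'(q^2-q'^2)t}\Phi_q,\Phi_{q'}\rangle\big|^2\gg\eta^8.\]

Divide $\R/\Z$ into $H^6$ equal arcs $I$, and let $\mathsf P_I$ be the corresponding spectral projections of $\mathsf V$. Any complex measure $\varsigma$ satisfies $\E_{i\in[H^6]}|\hat\varsigma(i)|^2\ll\sum_I|\varsigma|(I)^2$, as one sees by majorising the average with a Fej\'er kernel. The spectral measure of the pair of vectors above has $|\varsigma|(I)\le\|\mathsf P_I\Phi_q\|\|\mathsf P_I\Phi_{q'}\|$. Hence
\[\sum_I\big(\E_q\|\mathsf P_I\Phi_q\|^2\big)^2\gg\eta^8.\]
As $\sum_I\|\mathsf P_I\Phi_q\|^2\le1$, a single arc $I$ has $\E_q\|\mathsf P_I\Phi_q\|^2\gg\eta^8$. Take $\alpha\in I$. Since $q\le H^2$, we deduce that
\[\E_{q\in\cS}\big\|\E_{i\in[H^2]}e(-\alpha qi)\,\mathsf V^{qi}\Phi_q\big\|^2\gg\eta^8.\]

Now return to the variable $a=b/q$, using (B1), and put
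\[\psi_{a,n}(i)=\varphi(a,n\oplus h\lambda i/a)\,e(-\alpha i^2/2).\]
The last inequality becomes
\[\E_{a,n}\E_{q\in\cS}\big|\E_{i\in[H^2]}\psi_{a,n}(i+q)\overline{\psi_{a,n}(i)}\big|^2\gg\eta^8.\]
By Parseval's identity, the inner average agrees for $q\in[H^2]$ with the Fourier transform of a measure of mass $O(1)$. So does its squared modulus. By \eqref{sample} we may therefore replace $\cS$ by $[H^2]$. A second use of Parseval's identity gives
\[\E_{a,n}\sup_\theta\big|\E_{i\in[H^2]}\psi_{a,n}(i)e(\theta i)\big|\gg\eta^8.\]

Apart from its two ends, the progression $n\oplus(h\lambda/a)\cdot[H^2]$ meets each block in a full residue class modulo $h$. Expand the indicator of this class in additive characters. We find that, on average over $a$ and the blocks, $\varphi$ has correlation $\gg\eta^8/h$ with some $e(\phi)$, where $\phi$ is quadratic. Choose the constant term of $\phi$ on each block to make this correlation real and positive.
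\end{proof}

\section{Averaging projections and a structured model}\label{models}

Let $\theta_1,\dots,\theta_b$ be $[-1,1]$-valued functions on a probability space. Define
\[\Pi f=\sum_{z\in\{\pm1\}^b}\frac{\langle f,\varpi_z\rangle}{\langle1,\varpi_z\rangle}\varpi_z,\qquad\varpi_z=\prod_{i=1}^b\frac{2+z_i\theta_i}4.\]
The $\varpi_z$ sum to $1$, and each is at least $4^{-b}$. Unlike an ordinary conditional expectation, $\Pi f$ is a multilinear polynomial in the $\theta_i$. Part (iii) below is the argument of \cite[Lemma 6.5]{GS25}.

\begin{lemma}\label{energy}
\textup{(i)} We have $\|f-\Pi f\|_2^2\le\langle f-\Pi f,f\rangle$.

\textup{(ii)} Appending $\theta$ to the list increases $\langle f,\Pi f\rangle$ by at least $\frac14\langle f-\Pi f,\theta\rangle^2$.

\textup{(iii)} If $f\ge0$ then $\E f1_{\Pi f\le\delta}\le\delta$.
\end{lemma}
\begin{proof}
At each point draw independent signs $Z_i$ with means $\theta_i/2$, and let $\tilde f=\E(f\mid Z_1,\dots,Z_b)$. Averaging $\tilde f$ over the signs gives $\Pi f$, and $\langle f,\Pi f\rangle=\|\tilde f\|_2^2$. Hence $\|f-\Pi f\|_2^2\le\|f-\tilde f\|_2^2=\langle f-\Pi f,f\rangle$, which is (i). A new sign $Z$ satisfies $\E(f-\tilde f)Z=\frac12\langle f-\Pi f,\theta\rangle$, and (ii) follows by Pythagoras's theorem. For (iii), put $f'=f1_{\Pi f\le\delta}$. Then $(\E f')^2\le\langle f',\Pi f'\rangle\le\langle f',\Pi f\rangle\le\delta\,\E f'$.
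\end{proof}

\begin{proposition}\label{model}
There is an integer $D\le\eps^{-O(1)}$ with the following property. For every $f(a,n)$ with $0\le f\le\nu/2$, there are functions $F_k(a,n)\in[0,1]$, $k\in[S]$, such that:
\begin{enumerate}
\item[(a)] For all but $\eps^{-41}$ values of $k$, we have $|\Lambda_{k,\rho}(f-F_k,g_1,g_2,g_3)|\le\eps$ whenever $\rho\mid M_0$, $|g_1|\le\nu$ and $|g_2|,|g_3|\le1$.
\item[(b)] For all $\delta>0$ we have $\E_{a,n}f1_{F_k\le\delta}\le\delta$.
\item[(c)] For each direction $\lambda$ of level $k$ there is a function $F^*$ which on each block has the form $P\circ\phi$. Here $\phi:\Z\to\R^D$ is quadratic and $P:(\R/\Z)^D\to[0,1]$ has Fourier support in $\{-1,0,1\}^D$; both may depend on $a$ and the block. For any shifts $h(a)$ of size at most $M^{3S}$,
\[\E_{a,n}\,\nu(n)\,|F_k-F^*|^2(a,n\oplus h(a))\le2\eps^2.\]
\end{enumerate}
\end{proposition}
\begin{proof}
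We build a list of dual functions, working through the levels $k=S,S-1,\dots,1$. On reaching level $k$, set $F_k=\Pi f$ for the current list. If some dual function $\cD$ of level $k$ has $|\langle f-F_k,\cD\rangle|\ge\eps^{20}$, append it to the list.

As long as the list has length $b\le\eps^{-41}$, Lemma \ref{orth}(ii) gives $\langle\nu-1,\varpi_z\rangle\le1/S\le\langle1,\varpi_z\rangle$. Thus $0\le\langle f,\varpi_z\rangle\le\langle1,\varpi_z\rangle$. It follows that $\Pi f=\Psi(\cD_1,\dots,\cD_b)$ for a multilinear map $\Psi:[-1,1]^b\to[0,1]$, and that $\langle f,\Pi f\rangle\le1$. By Lemma \ref{energy}(ii), the length never exceeds $4\eps^{-40}$. Part (a) now follows from Lemma \ref{densify}, and (b) from Lemma \ref{energy}(iii).

For (c), note that each $\cD_i$ used in $F_k$ has level greater than $k$. We approximate it by a function $\cD_i^*$, obtained by applying $\Pi$ separately on each block with a list of functions $\cos2\pi\phi$. Suppose that $\|\cD_i-\cD_i^*\|_2>\eps^{42}$. Then Lemma \ref{energy}(i) allows us to apply Proposition \ref{inverse} to $\frac12(\cD_i-\cD_i^*)$. Appending the resulting cosine increases $\langle\cD_i,\cD_i^*\rangle$ by $\eps^{O(1)}$, by Lemma \ref{energy}(ii) and Cauchy--Schwarz over the blocks. So after $\eps^{-O(1)}$ steps we have $\|\cD_i-\cD_i^*\|_2\le\eps^{42}$.

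Put $F^*=\Psi(\cD_1^*,\dots,\cD_b^*)$, using separate torus coordinates for different $i$. This has the required form, and $\|F_k-F^*\|_2\le\eps$ because $\Psi$ is $1$-Lipschitz in each variable. Finally, for each $a$, the function $|F_k-F^*|^2$ is a combination of functions $E\chi$ as in Lemma \ref{orth}(ii), with coefficients of moderate total size. Inserting a shift of $\nu$ therefore changes its mean negligibly.
\end{proof}

\section{Simultaneous recurrence}

Fix a height $j$, and in this section let $\Delta=(u,v,w)$ range over the triangles of that height. Write $\ell=\ell_j$, $d_\Delta=d_v-d_u$ and $s_\Delta=2^{2S+d_u-2d_v+d_w}$.

The \emph{parameters} of $\Delta$ are $U,B_{uv},a,\sigma,k_j,t_j$. They are \emph{regular} if $U$ is regular, $a\in\cC_v$ and $\sigma/a\in\cC_w$, which happens with probability $1-O(1/S)$. Regular parameters determine the direction $\lambda=(\sigma/a)t_j$, and hence a partition into blocks. Let $z_\Delta\in[H]$ be the position of $n_{uv}$ in its block. By \eqref{sum}, passing from $x$ to $x+y$ moves this position to $z_\Delta+s_\Delta t_j'$. The parameters, blocks and positions are independent of $\ell$ and the $d_v$.

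Suppose that for each $\Delta$ and each $|d|<S$ we are given $P_{\Delta,d}$ and $\phi_{\Delta,d}$ of the kind in Proposition \ref{model}(c), determined by the parameters and the block of $\Delta$. We take them to be zero if the parameters are not regular. When $d=d_\Delta$ we write simply $P_\Delta$ and $\phi_\Delta$. Define
\[\pi=\E_{t\in I_\ell^*}\prod_\Delta P_\Delta\big(\phi_\Delta(z_\Delta+s_\Delta t)\big).\]

\begin{proposition}\label{recur}
Suppose that $\delta\le K^{-10}$ and $\delta^{4K^3}\ge\eps$. Outside an event of probability at most $\delta$, the following holds: if $P_\Delta(\phi_\Delta(z_\Delta))\ge\delta$ for all $\Delta$, then $\pi\ge\delta^{4K^3}$.
\end{proposition}

\subsection{Setting up the proof of the recurrence theorem}
For a quadratic $\phi$ write $\phi^z(t)=\phi(z+t)-\phi(z)$. Let $\cN_\ell$ be the set of polynomials $\psi_1t+\psi_2t^2$ with $\|\psi_mL^{m(S-\ell)}\|\le L^{-2m\ell}$ for $m=1,2$. These sets shrink as $\ell$ grows, and they have the following properties.
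\begin{itemize}
\item[(N1)] Take a linear combination of elements of $\cN_\ell$, with multipliers in $\frac1L\Z$ whose absolute values sum to at most $L$. The result lies in $\cN_{\ell-1}$. Different multipliers may be used for the two coefficients.
\item[(N2)] If $\phi^z\in\cN_\ell$ and $h\in\pm I_{\ell+i}$ with $i\ge0$, then $\phi^{z+h}\in\cN_{\ell-i-1}$.
\item[(N3)] If $\psi\in\cN_{\ell+1}$ then $e(\psi)=1+O(1/L)$ on $I_\ell$.
\item[(N4)] If $\psi(0)=0$ and $\psi\notin\cN_{\ell-1}$, then the means of $e(\psi)$ on $I_\ell$ and on $I_\ell^*$ are $O(S^{-c})$.
\end{itemize}
The first three follow directly from the definition. For (N4) we use \eqref{sample} and Weyl's inequality in the following form \cite[Proposition 4.3]{GT12}: if $\eta<\frac12$ and $|\E_{i\in[X]}e(\alpha_1i+\alpha_2i^2)|\ge\eta$, then some positive integer $q\le\eta^{-O(1)}$ has $\|q\alpha_m\|\le\eta^{-O(1)}X^{-m}$ for $m=1,2$. With $\eta=S^{-c}$, this $q$ divides $L$.

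\smallskip\emph{Stability.} Let $\Xi=\Z^D\cap[-2/\eps,2/\eps]^D$. For a tuple $\xi=(\xi_\Delta)$ of elements of $\Xi$, put
\[\psi_\xi(t)=\sum_\Delta(\xi_\Delta\cdot\phi_\Delta)^{z_\Delta}(s_\Delta t),\qquad\tau(\xi)=\E_{t\in I_\ell^*}e(\psi_\xi(t)).\]
Call an outcome \emph{stable} if every $\psi_\xi$ which lies in $\cN_{\ell-30}$ also lies in $\cN_{\ell+30}$. The polynomials $\psi_\xi$ do not depend on $\ell$, and each excludes at most $60$ values of $\ell$. So unstable outcomes have negligible probability.

\smallskip\emph{Cells.} Tile $[H]$ by translates of $I_{\ell-12}$, and let $z_\Delta^0+I_{\ell-12}$ be the \emph{cell} containing $z_\Delta$. The \emph{data} of $\Delta$ consist of $\ell$, the parameters, the block and the cell. Suppose that a quadratic $\psi$ and a number $|\gamma|\le1$ are determined by these data, with $\gamma=0$ for irregular parameters. Then
\begin{equation}\label{cell}
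\E\,\gamma\,e(\psi(z_\Delta))=\E\,\gamma\,\E_{t\in I_{\ell-12}}e(\psi(z_\Delta^0+t))+O(1/S).
\end{equation}
Indeed, \eqref{law} and Lemma \ref{orth}(ii) let us replace the law of $n_{uv}$ by $\mu$ on both sides. This is all that we use about the positions $z_\Delta$. We assume nothing about their joint law.

\smallskip\emph{Rigid phases.} A family $(\chi_d)_{|d|<S}$ of quadratics is \emph{rigid} if, for some real $\alpha_1,\dots,\alpha_5$ and up to constant terms,
\[\chi_d(z)=(\alpha_12^d+\alpha_24^d+\alpha_316^d)z+(\alpha_44^d+\alpha_516^d)z^2.\]
Rigid families form a real vector space which is closed under translation of $z$.

Fix the data of $\Delta$. Say that $\chi$ \emph{matches} a pair $(d,\zeta)$, with $\zeta\in\Xi$, if
\[(\zeta\cdot\phi_{\Delta,d}-\chi_d)^{z_\Delta^0}\in\cN_{\ell-3}.\]
Put $\eta=\eps^39^{-DK^3}$. Start a list with the zero family, and keep appending rigid families which match at least $\eta^4S/10$ previously unmatched pairs, for as long as this is possible. The final list has moderate length and can be taken to depend only on the data. Let $V_{\Delta,d}\subset\Q^D$ be spanned by the $\zeta$ for which $(d,\zeta)$ is matched by a family on the list, and write $V_\Delta=V_{\Delta,d_\Delta}$.

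Let $\bar P_\Delta$ be obtained from $P_\Delta$ by deleting the Fourier coefficients outside $V_\Delta$. It is an average of translates of $P_\Delta$, so it takes values in $[0,1]$. For each apex $w$, define
\[\bar p_w=\prod_{\Delta\text{ with apex }w}\bar P_\Delta(\phi_\Delta(z_\Delta)),\qquad\bar\pi_w=\E_{t\in I_\ell^*}\prod_{\Delta\text{ with apex }w}\bar P_\Delta\big(\phi_\Delta(z_\Delta+s_\Delta t)\big).\]

\subsection{Proof of the recurrence theorem}
We need three lemmas. The first two justify passing from $P_\Delta$ to $\bar P_\Delta$. The third is our substitute for a measure-preserving shift.

\begin{lemma}\label{step1}
Write $p=P_\Delta(\phi_\Delta(z_\Delta))$ and $\bar p=\bar P_\Delta(\phi_\Delta(z_\Delta))$. For $0\le m\le1/\eps$, the quantity $\E(p-\bar p)\bar p^{\,m}$ is negligible.
\end{lemma}
\begin{proof}
The Fourier expansion has moderately many terms, each with a frequency $\zeta\in\Xi\setminus V_\Delta$. By \eqref{cell} and (N4), it suffices to show that $(\zeta\cdot\phi_\Delta)^{z_\Delta^0}\notin\cN_{\ell-13}$ for stable outcomes. Suppose otherwise. By (N2) and (N1), the polynomial $(\zeta\cdot\phi_\Delta)^{z_\Delta}(s_\Delta t)$ lies in $\cN_{\ell-16}$, and hence in $\cN_{\ell+30}$. Reversing these two steps shows that the zero family matches $(d_\Delta,\zeta)$. This contradicts $\zeta\notin V_\Delta$.
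\end{proof}

\begin{lemma}\label{step2}
We have $\E|\pi-\prod_w\bar\pi_w|\le\eps^2$.
\end{lemma}
\begin{proof}
Fix a tuple $\xi$ with entries in $\{-1,0,1\}^D$, and let $\xi[w]$ be its restriction to the triangles with apex $w$. The contributions of $\xi$ to $\pi$ and to $\prod_w\bar\pi_w$ are the same $1$-bounded multiple of
\begin{equation}\label{two}
\tau(\xi)\qquad\text{and}\qquad\prod_\Delta1_{\xi_\Delta\in V_\Delta}\prod_w\tau(\xi[w])
\end{equation}
respectively. We make two claims.

\emph{Claim 1. With probability at least $1-1/S$, if $\psi_\xi\in\cN_{\ell-1}$ then $\psi_{\xi[w]}\in\cN_{\ell-2}$.} Fix everything except $d_w$. An apex never occurs as $u$ or $v$ in a triangle of the same height. So $\psi_\xi(t)=\psi'(t)+\psi''(2^{d_w}t)$ for fixed $\psi',\psi''$, the second summand being $\psi_{\xi[w]}$. If $\psi_\xi\in\cN_{\ell-1}$ for two values of $d_w$, then (N1) gives $\psi_{\xi[w]}\in\cN_{\ell-2}$ for all values.

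\emph{Claim 2. For $\Delta=(u,v,w)$, the probability that $\psi_{\xi[w]}\in\cN_{\ell-1}$ and $\xi_\Delta\notin V_\Delta$ is less than $\eta$.} Fix everything except $(p,q)=(d_u,d_v)$. Suppose that the event holds on a set $\mathcal E\subset[S]^2$ of size at least $\eta S^2$. By Cauchy--Schwarz, applied twice,
\[\sum_{q_0,d}\Big(\sum_p1_{\mathcal E}(p,q_0)1_{\mathcal E}(p,p+d)\Big)^2\ge\tfrac12\eta^4S^4.\]
The left side counts the tuples $(p,b,d,q_0)$ for which
\[(p,p+d),\quad(p+b,p+b+d),\quad(p,q_0),\quad(p+b,q_0)\]
all lie in $\mathcal E$. Discard those with $b=0$. We can then fix $b$, $q=p+d$ and $d_0=q_0-p$ so that at least $\eta^4S/10$ values of $d$ remain.

Let $m\in\{1,2\}$ and $\beta=2^{-m}$. Let $\gamma_d$ be $2^{m(2S+d_w)}$ times the coefficient of $t^m$ in $(\xi_\Delta\cdot\phi_{\Delta,d})^{z_\Delta}$. No other triangle with apex $w$ contains both $u$ and $v$. So, as a function of $(d_u,d_v)$, the coefficient of $t^m$ in $\psi_{\xi[w]}$ has the form
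\[\gamma_{d_v-d_u}\beta^{2d_v-d_u}+A(d_u)+B(d_v).\]
The alternating sum of its values at our four points is
\[\gamma_d\beta^{q+d}(\beta^b-1)+B(q+b)-B(q)-\beta^{q-d+2d_0}(\gamma_{d_0-b}\beta^{-b}-\gamma_{d_0}).\]
Dividing by $\beta^{q+d}(\beta^b-1)$ gives $\gamma_d-\gamma'2^{md}-\gamma''4^{md}$, where $\gamma',\gamma''$ do not depend on $d$. By (N1), there is therefore one rigid family $\chi$ with $(\xi_\Delta\cdot\phi_{\Delta,d}-\chi_d)^{z_\Delta}\in\cN_{\ell-2}$ for all the remaining $d$. By (N2) it matches all these pairs $(d,\xi_\Delta)$. None of them is matched by the list, since $\xi_\Delta\notin V_{\Delta,d}$. This contradicts the construction of the list and proves the claim.

Now take a stable outcome outside the exceptional events of the two claims. If $\psi_\xi\in\cN_{\ell-1}$, then every $\psi_{\xi[w]}$ lies in $\cN_{\ell+30}$ and every $\xi_\Delta$ lies in $V_\Delta$. Both expressions in \eqref{two} are then $1+O(K/L)$. If $\psi_\xi\notin\cN_{\ell-1}$, then stability and (N1) show that some $\psi_{\xi[w]}\notin\cN_{\ell-1}$. Both expressions are then $O(S^{-c})$. Summing over the at most $3^{DK^3}$ tuples $\xi$ proves the lemma.
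\end{proof}

\begin{lemma}\label{step3}
For each apex $w$ and $0\le m\le1/\eps$, the quantity $\E(\bar p_w-\bar\pi_w)\bar\pi_w^m$ is negligible.
\end{lemma}
\begin{proof}
Here $\Delta$ ranges over the triangles with apex $w$. Fourier expansion gives moderately many terms
\begin{equation}\label{term}
\E\Big[\big(1-\tau(\xi^0)\big)\prod_{i=1}^m\tau(\xi^i)\prod_\Delta\gamma_\Delta\,e\big(\xi_\Delta\cdot\phi_\Delta(z_\Delta)\big)\Big],\qquad\xi=\xi^0+\dots+\xi^m.
\end{equation}
Each $\gamma_\Delta$ is $1$-bounded, is determined by $d_\Delta$ and the data of $\Delta$, and vanishes unless $\xi_\Delta^i\in V_\Delta$ for all $i$. Call $\Delta$ \emph{active} if $(\xi_\Delta\cdot\phi_\Delta)^{z_\Delta^0}\notin\cN_{\ell-15}$.

First consider a stable outcome with no active triangle. Then $\psi_\xi\in\cN_{\ell-20}$ by (N2) and (N1). If $\psi_{\xi^i}\notin\cN_{\ell-1}$ for some $i\ge1$, then $\tau(\xi^i)=O(S^{-c})$. Otherwise $\psi_{\xi^0}\in\cN_{\ell-21}$, so $\tau(\xi^0)=1+O(1/L)$ by stability. In both cases the integrand is negligible.

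Split the remaining outcomes according to the first active triangle, which we now call $\Delta=(u,v,w)$. The indicator of this event can be absorbed into the coefficients $\gamma$. Write each $\tau(\xi^i)$ as an average over $t^i\in I_\ell^*$, taking $t^0=0$ for the summand $1$ in $1-\tau(\xi^0)$. Fix $\ell$, $d_w$ and the $t^i$. The integrand becomes a product over the triangles, and the factor belonging to $\Delta$ is
\[\Theta(d_u,d_v)=\gamma_\Delta\,e\Big(\sum_{i=0}^m\xi_\Delta^i\cdot\phi_\Delta(z_\Delta+s_\Delta t^i)\Big).\]
Every other factor omits $d_u$ or $d_v$. By Cauchy--Schwarz, the average of the product over all the exponents is bounded by $\|\Theta\|_\square$, where
\[\|\Theta\|_\square^4=\E_{p,p',q,q'\in[S]}\Theta(p,q)\overline{\Theta(p',q)}\,\overline{\Theta(p,q')}\,\Theta(p',q').\]
It remains to show that $\E\|\Theta\|_\square$ is negligible. This involves only the single triangle $\Delta$.

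Given the data, choose for each $d$ a basis of $V_{\Delta,d}$ consisting of matched vectors, together with families from the list which match them. These choices divide the values of $d$ into moderately many classes. By the triangle inequality we may suppose that $\gamma_\Delta$ is supported on one class.

By Cramer's rule, the coordinates of $\xi_\Delta^i$ in the chosen basis are ratios of moderate integers. So (N1) provides rigid families $\chi^i$, with sum $\chi$, such that throughout the class
\begin{equation}\label{close}
(\xi_\Delta^i\cdot\phi_{\Delta,d}-\chi_d^i)^{z_\Delta^0}\in\cN_{\ell-4},\qquad(\xi_\Delta\cdot\phi_{\Delta,d}-\chi_d)^{z_\Delta^0}\in\cN_{\ell-4}.
\end{equation}
Since $s_\Delta t^i\in I_{\ell+1}\cup\{0\}$, (N2) allows us to move the base point in the first relation to $z_\Delta^0+s_\Delta t^i$, at the cost of replacing $\cN_{\ell-4}$ by $\cN_{\ell-10}$. By (N3), up to a negligible error,
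\[\Theta(p,q)=\gamma(p,q)\,e(\Psi_{p,q}(z_\Delta)),\qquad\Psi_{p,q}(z)=\sum_i\chi_{q-p}^i\big(z+2^{2S+p-2q+d_w}t^i\big),\]
where the $1$-bounded numbers $\gamma(p,q)$ are determined by the data. The definition of rigidity gives
\begin{equation}\label{mixed}
\Psi_{p,q}^{z_\Delta^0}(t)=\chi_{q-p}^{z_\Delta^0}(t)+(\gamma'2^{-p}+\gamma''2^{2q-3p})\,t
\end{equation}
with $\gamma',\gamma''$ independent of $p$ and $q$.

Apply \eqref{cell} and (N4) to $\E\|\Theta\|_\square^4$. We need only consider data for which
\[(\Psi_{p,q}-\Psi_{p',q}-\Psi_{p,q'}+\Psi_{p',q'})^{z_\Delta^0}\in\cN_{\ell-13}\]
for a proportion at least $S^{-1/10}$ of the quadruples. For such data and suitable $p',q'$, the K\H{o}v\'ari--S\'os--Tur\'an theorem gives a $5\times5$ grid of pairs $(p,q)$ on which this holds. The left side is a polynomial in $2^{-p}$ and $2^q$ of degree at most $4$ in each. By \eqref{mixed}, its terms in $2^{q-p}$, $4^{q-p}$ and $16^{q-p}$ add up to exactly $\chi_{q-p}^{z_\Delta^0}$. Lagrange interpolation and (N1) now show that $\chi_d^{z_\Delta^0}\in\cN_{\ell-14}$ for every $d$; the denominators which arise all divide $L$. By \eqref{close}, $\Delta$ is then inactive throughout the class. So $\Theta=0$ for such data, and the lemma follows.
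\end{proof}

\begin{proof}[Proof of Proposition \ref{recur}]
Put $N_1=\lceil\delta^{-3}\rceil$ and $N_2=N_1^{K^2+1}\le1/\eps$. We have $z(1-z)^m\le1/m$ on $[0,1]$. Expanding by the binomial theorem, Lemmas \ref{step1} and \ref{step3} therefore give
\[\E\,p(1-\bar p)^{N_1}\le2/N_1,\qquad\E\,\bar p_w(1-\bar\pi_w)^{N_2}\le2/N_2.\]
The first inequality shows that $\PP(p\ge\delta,\ \bar p\le1/N_1)\ll\delta^2$ for each triangle. The second shows that $\PP(\bar p_w\ge N_1^{-K^2},\ \bar\pi_w\le1/N_2)\ll\delta^3$ for each apex. By Lemma \ref{step2}, $|\pi-\prod_w\bar\pi_w|\le\eps$ with probability at least $1-\eps$. These exceptional events have total probability at most $\delta$. Outside them, the hypothesis gives $\pi\ge N_2^{-K}-\eps\ge\delta^{4K^3}$.
\end{proof}

\section{Proof of the main theorem}

Let $N\ge\exp(R^{2K+2})$. By \eqref{size}, it suffices to derive a contradiction from an $r$-colouring of $[N]$ with no monochromatic $\{x,y,x+y,xy\}$ with $x>y>2$. Note that every $X_{uv}$ receives a colour.

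\subsection{The models}
Let $\Delta$ be a triangle of height $j$ and let $A$ be a colour class. For each regular $U$ and each value of $B_{uv}$ and $d$, apply Proposition \ref{model} to
\[f(a,n)=\tfrac12\nu(n)1_A(B_{uv}2^da\,n).\]
Define random variables
\[F_{\Delta,A}=F_{k_j}(a,n),\qquad F_{\Delta,A}^+=F_{k_j}(a,n\oplus\rho t_j\sigma/a^2).\]
These are the values of the model at $x$ and at $x+y$. We set both to zero if the parameters are not regular.

Fix all the random choices other than $n$, the $a_v$, $k_j$ and $t_j$. Then $x$ is a function of $(a,n)$, $y$ is a function of $(\sigma/a,t_j)$, and $xy$ is a function of $(\sigma,n,t_j)$. So we may take $g_1=\nu(n)1_A(x)$, $g_2=1_A(y)$ and $g_3=1_A(xy)$. By \eqref{sum} and our assumption on the colouring, $\Lambda_{k,\rho}(f,g_1,g_2,g_3)=0$ for every $k$. Proposition \ref{model}(a) gives $\Lambda_{k,\rho}(F_k,g_1,g_2,g_3)\le\eps$ for all but a negligible proportion of $k$. Since $0\le F_k\le1$, we may use \eqref{law} and (B1) to conclude that
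\begin{equation}\label{upper}
\E\,1_A(x)1_A(y)1_A(xy)F_{\Delta,A}^+\le2\eps.
\end{equation}

In the same way, part (b) gives
\begin{equation}\label{calib}
\PP(x\in A,\ F_{\Delta,A}\le2\delta)\le5\delta\qquad(\delta\ge\eps).
\end{equation}
Apply part (c) with $\lambda=(\sigma/a)t_j$, and with the shifts $0$ and $\rho\lambda/a$. It gives $P=P_{\Delta,A}$ and $\phi=\phi_{\Delta,A}$, determined by $d_\Delta$, the parameters and the block, such that
\begin{equation}\label{approx}
\E\big|F_{\Delta,A}-P(\phi(z_\Delta))\big|\le2\eps,\qquad\E\big|F_{\Delta,A}^+-P(\phi(z_\Delta+s_\Delta t_j'))\big|\le2\eps.
\end{equation}
Here the event $z_\Delta+\rho>H$ has negligible probability, by Cauchy--Schwarz and Lemma \ref{forms}, since $\rho\le H/L$.

\subsection{Positivity for all sums}
Let $A(\Delta)$ be the colour class of $x=X_{uv}$, and let $Z_j$ be the product of $F_{\Delta,A(\Delta)}^+$ over all triangles of height at most $j$. We show by induction that
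\begin{equation}\label{lower}
\E Z_j\ge\delta_j.
\end{equation}
This is clear for $j=0$. Suppose that it holds for $j-1$, and put $\delta=\delta_{j-1}^2$.

Apply Proposition \ref{recur} at height $j$ for each of the at most $r^{K^3}$ ways of assigning a colour class to each triangle. Combine this with \eqref{calib} and the first part of \eqref{approx}. Outside an event of probability at most
\[r^{K^3}\delta+rK^3(5\delta+2\eps/\delta)\le\tfrac12\delta_{j-1},\]
the quantity $\pi$ formed with the classes $A(\Delta)$ is at least $\delta^{4K^3}$. Neither these classes nor $Z_{j-1}$ depends on $t_j'$. So we may average over $t_j'$ first, and the second part of \eqref{approx} gives
\[\E Z_j\ge\E Z_{j-1}\pi-2rK^3\eps\ge\tfrac12\delta_{j-1}^{8K^3+1}-2rK^3\eps\ge\delta_{j-1}^{K^4}=\delta_j.\]
This proves \eqref{lower}.

Finally, give the pair $\{u,v\}$ the colour of $X_{uv}$. By Lemma \ref{ramsey}, every outcome has a triangle for which $x$, $y$ and $xy$ have the same colour. All factors of $Z_J$ lie in $[0,1]$, so
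\[Z_J\le\sum_{\Delta,A}1_A(x)1_A(y)1_A(xy)F_{\Delta,A}^+.\]
By \eqref{upper} and \eqref{lower}, it follows that $\delta_J\le2rK^3\eps$. This is false, since $\eps=\delta_J^{K^4}$. Theorem \ref{main} is proved. \qed

\section{Further remarks}

Two of the four exponentials come from iterating a polynomial loss $J$ times, which makes $\eps$ doubly exponentially small. The third comes from Proposition \ref{recur}, where we control all the characters in a box of dimension $\eps^{-O(1)}$. The fourth arises because this accuracy requires $y$ to be divisible by every prime up to $S$. Removing either of the last two losses would give a triple exponential bound. We do not know the true order of growth.

Our argument does not give bounds for the full theorem of \cite{Ope26} on subset sums and products of $k\ge3$ variables. There, several sums share their largest term. Both the inverse theorem and the recurrence theorem would have to be replaced by versions which allow for this.

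\appendix
\section{Correlations of divisor weights}\label{app}

\begin{proof}[Proof of Lemma \ref{forms}]
Expand the weights using independent copies $m^{(1)},\dots,m^{(b)}$ of $m$. By the Chinese remainder theorem, up to a factor $1+O(Y^{-1/2})$ the average equals
\[\E\,\frac{m^{(1)}\cdots m^{(b)}}{\operatorname{lcm}(m^{(1)},\dots,m^{(b)})}\,1_{\mathcal G},\]
where $\mathcal G$ is the event that the congruences $n\oplus h_i\equiv0\pmod{m^{(i)}}$ have a common solution.

We have $\PP(q\mid m)\le(2K)^{\Omega(q)}/q$, where $\Omega$ counts prime factors with multiplicity, and all prime factors of $m$ lie in $(R,Y]$. In particular the $m^{(i)}$ are pairwise coprime with probability $1-O(K^2/R)$. This gives the lower bound.

Let $\mathcal P$ be the set of primes in $(R,Y]$ which divide $U\prod_{i<i'}(h_i-h_{i'})$. On $\mathcal G$, every prime dividing two of the $m^{(i)}$ lies in $\mathcal P$. So the integrand is at most
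\[\prod_{p\in\mathcal P}\ \sum_{\alpha_1,\dots,\alpha_b\ge0}p^{\sum_i\alpha_i-\max_i\alpha_i}\prod_i1_{p^{\alpha_i}\mid m^{(i)}}.\]
Multiplying out and taking expectations gives the upper bound
\[\prod_{p\in\mathcal P}\sum_{\alpha\ge0}\Big(\frac{(4K)^b}p\Big)^\alpha\le\exp\Big(2(4K)^{64}\sum_{p\in\mathcal P}\frac1p\Big).\]
The last sum is always $O(\log\log Y)=O(K^2\log S)$. If the $h_i$ are distinct it is $O(R^{-1/2})$, because $U$ is regular and the differences have $O(S\log M)$ prime factors. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{orth}]
Let $q=M^S\prod_l(M_0^5l)$, where $l$ runs over the slopes $l_1,l_2$ of all the basic functions present. Replace $n$ by $n\oplus q(i_1+i_2+i_3)$, with $i_1,i_2,i_3$ uniform in $[L^{1/2}]$. In each basic function replace $t$ by $t-qi_1/l_1-qi_2/l_2$. This shift is a multiple of $M^S$ of size at most $M^{S+1}$, so it changes the uniform law on $T_k$ by $O(1/M)$. After these substitutions the factors $\beta_1$, $\beta_2$ and $\beta_0$ are independent of $i_1$, $i_2$ and $i_3$ respectively.

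For (i), apply Cauchy--Schwarz once for each of $i_1,i_2,i_3$, keeping the majorants $\nu+1$ as weights, as in \cite[Proposition 5.3]{GT08}. Each application costs a factor $O(1)$ by Lemma \ref{forms}. The eighth power of the average is thus bounded by a constant times the mean of a product of $8$ values of $\nu-1$ and $16$ values of $\nu+1$. The $24$ shifts are distinct linear forms in the averaging variables, so they take distinct values with probability $1-O(L^{-1/2})$. By Lemma \ref{forms}, this mean is
\begin{equation}\label{last}
O(R^{-1/3}+2^{\sqrt S}L^{-1/2}).
\end{equation}

For (ii), make the further shift $h_0(i_4+i_5+i_6)$, again with variables in $[L^{1/2}]$. This leaves the current progression of the partition with probability $O(L^{-1/2})$. By Cauchy--Schwarz, ignoring that event costs $O(2^{\sqrt S}L^{-1/4})$. The quadratic phase then factors into $1$-bounded functions, each of which omits one of $i_4,i_5,i_6$. Six applications of Cauchy--Schwarz bound the $64$th power of the average by the mean of a product of $64$ values of $\nu-1$. This mean is again bounded by \eqref{last}.
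\end{proof}

\end{document}
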